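\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{con}[theo]{Conjecture}
\newtheorem{fact}[theo]{Fact}
\newtheorem{defi}[theo]{Definition}

\newenvironment{proof}{\noindent{\it Proof.}}{\hfill\rule{6pt}{6pt}\vspace*{2ex}}
\newcommand{\bnu}{\boldsymbol{\nu}}

\begin{document}
\title{Lagrangians of $3$-uniform hypergraphs and non-jumping Tur\'an densities below $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Tur\'an density and the Lagrangian density of a family of $r$-uniform hypergraphs are both limits of numbers $r!\lambda(G)$, where $\lambda(G)$ is the Lagrangian of $G$. A number is a non-jump if these values accumulate to it from above. For $r=3$, Erd\H{o}s showed that every number below $2/9$ is a jump. The smallest non-jump found so far is $4/9$, and Liu and Mubayi conjectured that there is no smaller one. We disprove this conjecture by constructing a non-jump less than $0.247$. Applying the construction, we show that for some $\delta>0$ every number in $[1/4-\delta,1/4]$ is the Tur\'an density and the Lagrangian density of a family of $3$-uniform hypergraphs. In particular, a whole interval of non-jumps lies below the interval $[0.2871,8/27)$ of jumps found by Baber and Talbot.
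\end{abstract}

\section{Introduction}

An {\em $r$-graph} $G$ has a vertex set $V(G)$ and a family of $r$-element subsets of $V(G)$, called edges. We identify $G$ with its family of edges and abbreviate $\{x,y,z\}$ to $xyz$. Hypergraphs are finite unless we say otherwise. The {\em density} of an $r$-graph $G$ on $n$ vertices is $|G|/\binom nr$. We write $K_4^{3-}$ for the $3$-graph with four vertices and three edges.

Let $\mathcal F$ be a possibly infinite family of $r$-graphs. An $r$-graph is {\em $\mathcal F$-free} if none of its subgraphs is isomorphic to a member of $\mathcal F$. As $n\to\infty$, the largest density of an $\mathcal F$-free $r$-graph on $n$ vertices tends to a limit $\pi(\mathcal F)$, the {\em Tur\'an density} of $\mathcal F$. See \cite{Keevash} for a survey.

\begin{defi}
A weighting of an $r$-graph $G$ is a nonnegative vector $w$ indexed by $V(G)$ whose coordinates sum to $1$. Put
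$$\lambda(G,w)=\sum_{e\in G}\prod_{v\in e}w_v .$$
The Lagrangian $\lambda(G)$ is the maximum of $\lambda(G,w)$ over all weightings. The Lagrangian density of a family $\mathcal F$ is
$$\pi_\lambda(\mathcal F)=\sup\{r!\lambda(G): G\text{ is }\mathcal F\text{-free}\}.$$
\end{defi}

Uniform weightings show that $\pi(\mathcal F)\le\pi_\lambda(\mathcal F)$. Both densities are known in few cases. For instance, Wu and Peng \cite{WP} found the Lagrangian densities of the $3$-uniform linear paths with three and four edges, while the density of $K_4^{3-}$, which they single out, is still unknown. In this paper we ask which numbers can occur as such densities.

For graphs, the theorem of Motzkin and Straus \cite{MS} shows that $2\lambda(G)$ is always one of $0,\frac12,\frac23,\frac34,\dots$. These values have no accumulation point from above, and Erd\H{o}s expected the same of hypergraphs.

\begin{defi}
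A number $\alpha\in[0,1)$ is a jump for $r$-graphs if there is $\eta>0$ with the following property. For all $\varepsilon>0$ and $k\ge r$, every sufficiently large $r$-graph of density at least $\alpha+\varepsilon$ has a $k$-vertex subgraph of density at least $\alpha+\eta$. Otherwise $\alpha$ is a non-jump.
\end{defi}

Erd\H{o}s \cite{Erdos} proved that all numbers in $[0,r!/r^r)$ are jumps, and he conjectured that all numbers in $[0,1)$ are. Frankl and R\"odl \cite{FR} used Lagrangians to refute this for every $r\ge3$. Since then a main problem has been to find out how small a non-jump can be. For $r=3$, Frankl, Peng, R\"odl and Talbot \cite{FPRT} obtained the non-jump $5/9$. This was lowered to $12/25$ by Yan and Peng \cite{YP}, to $0.455\ldots$ by Randall Shaw \cite{Shaw}, and to $4/9$ by Liu and Mubayi \cite{LM}. Liu and Pikhurko \cite{LP} showed that for every $r\ge 3$ the Tur\'an densities fill an interval ending at $1$. For large $r$, Gillott and Randall Shaw \cite{GS} found non-jumps throughout an interval that starts at a constant multiple of $r!/r^r$. In the other direction we have the following result.

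\begin{theo}{\em (\cite{BT})}\label{theoBT}
Every number in $[0.2299,0.2316)$ or in $[0.2871,8/27)$ is a jump for $3$-graphs.
\end{theo}

The value $4/9$ is a natural barrier. The method of Frankl and R\"odl uses $3$-graphs in which the link of some vertex contains a large clique, and as the clique grows this alone forces $3!\lambda\ge 4/9-o(1)$. Liu and Mubayi proposed that the barrier is the truth.

\begin{con}{\em (\cite{LM})}\label{con1}
The smallest non-jump for $3$-graphs is $4/9$.
\end{con}

We show that non-jumps already occur within $0.025$ of Erd\H{o}s's bound $2/9$.

\begin{theo}\label{main1}
There is a non-jump $\alpha$ for $3$-graphs with $0.246<\alpha<0.247$.
\end{theo}

\begin{theo}\label{main2}
There is $\delta>0$ such that for every $\gamma\in[1/4-\delta,1/4]$ some family $\mathcal F$ of $3$-graphs has $\pi(\mathcal F)=\pi_\lambda(\mathcal F)=\gamma$. Every number in $[1/4-\delta,1/4)$ is a non-jump for $3$-graphs.
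\end{theo}

Together with Theorem \ref{theoBT}, this shows that the jumps for $3$-graphs do not form an initial segment of $[0,1)$. Intervals of jumps and intervals of non-jumps alternate.

Our construction does not follow the method of Frankl and R\"odl. We start from an iterated construction on the tight $5$-cycle, with one vertex $p$ whose presence raises the Lagrangian very slightly. We then delete edges through $p$ so that the advantage of $p$ drops to any prescribed smaller amount. The difficulty is that an iterated construction contains many copies of itself, so an optimum weighting can usually avoid deleted edges by skipping some levels. We prevent this by keeping edges that tie consecutive levels together. Iterated blow-ups are a standard tool, see \cite{FF,MR,Pikhurko}. The use of nested substitutions to pass from a convergent sequence to many densities is in the spirit of \cite{Pikhurko,LP}.

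Section 2 collects the Lagrangian computations that we need. Theorem \ref{main1} is proved in Section 3, in a quantitative form, and Theorem \ref{main2} is deduced from it in Section 4.

\section{Some properties of the Lagrangian function}

From now on $r=3$. We write $\rho(G,w)=6\lambda(G,w)$, $\rho(G)=6\lambda(G)$ and $w(U)=\sum_{v\in U}w_v$. Let $\Pi$ be the closure of the set $\{\rho(G): G\text{ is a finite $3$-graph}\}$.

We also use countably infinite $3$-graphs. For these, $\rho(G)$ is the supremum of $\rho(G,w)$ over all weightings. Weightings of finite support give the same supremum, so again $\rho(G)\in\Pi$.

To {\em substitute} $3$-graphs $G_v$ for the vertices $v$ of $G$, take disjoint copies of the $G_v$ and, for every edge $xyz\in G$, add all triples with one vertex in each of $G_x,G_y,G_z$. A weighting of the new $3$-graph is described by a weighting $w$ of $G$ and weightings $\nu_v$ of the $G_v$. Its value is
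\begin{equation}\label{eqsub}
\rho(G,w)+\sum_{v}w_v^3\,\rho(G_v,\nu_v).
\end{equation}
If no $G_v$ has an edge, we get a {\em blow-up} of $G$, which has the same Lagrangian as $G$. By (\ref{eqsub}) and continuity we have the next fact.

\begin{fact}\label{factsub}
If $\gamma_v\in\Pi$ for all $v\in V(G)$, then $\max_w\{\rho(G,w)+\sum_v\gamma_vw_v^3\}\in\Pi$.
\end{fact}

The following is well known, see \cite{FR,Pikhurko}.

\begin{fact}\label{factjump}
$(i)$ If $\Pi$ meets $(\alpha,\alpha+\eta)$ for every $\eta>0$, then $\alpha$ is a non-jump.\\
$(ii)$ If $\Pi$ meets $(\gamma-\eta,\gamma)$ for every $\eta>0$, then the family $\mathcal F=\{F:\rho(F)>\gamma\}$ has $\pi(\mathcal F)=\pi_\lambda(\mathcal F)=\gamma$.
\end{fact}
\begin{proof}
Every $G$ has arbitrarily large blow-ups whose densities tend to $\rho(G)$. A $k$-vertex subgraph of a blow-up of $G$ has at most $\lambda(G)k^3$ edges, so its density is at most $\rho(G)+O(1/k)$. For $(i)$, apply this to a $3$-graph with $\alpha<\rho(G)<\alpha+\eta/2$ and to a large $k$. For $(ii)$, note that $G$ is $\mathcal F$-free exactly when $\rho(G)\le\gamma$, and that this property passes to blow-ups.
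\end{proof}

A polynomial on a simplex has a {\em sharp maximum} if it has a unique maximizer, all coordinates of the maximizer are positive, and the Hessian there is negative definite on vectors with coordinate sum zero. The last condition says that the polynomial drops at least quadratically near the maximizer. Put
$$h(\gamma)=\frac{8}{(6-\gamma)^2}.$$

\begin{lemma}\label{lemedge}
Let $0<\gamma\le1/4$. The maximum of $6xyz+\gamma(x^3+y^3)$ on the simplex is $\max\{\gamma,h(\gamma)\}$. It is sharp if $h(\gamma)>\gamma$.
\end{lemma}
\begin{proof}
With $s=x+y=1-z$, the polynomial equals
$$\tfrac32s^2(1-s)+\tfrac\gamma4s^3-\tfrac34(2z-\gamma s)(x-y)^2 .$$
If $2z\le\gamma s$, this is at most its value at $|x-y|=s$, which is $\gamma s^3\le\gamma$. The sum of the first two terms has its unique maximum $h(\gamma)$ at $s=4/(6-\gamma)$, where its second derivative is $-3$ and $2z>\gamma s$. The lemma follows.
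\end{proof}

Let $\beta_0=\sqrt3-\frac32=0.2320\ldots$ and $\beta_{n+1}=h(\beta_n)$. The function $h$ is increasing, $\beta_1=0.2404\ldots$, and $h(0.2413)<0.2413$. Hence $\beta_0<\beta_1<\dots<0.2413$.

We define $3$-graphs $S_n$ with $2^n$ distinguished vertices, called {\em slots}. The $3$-graph $S_0$ is a single slot. To obtain $S_{n+1}$, substitute copies of $S_n$ for two vertices of an edge. The third vertex is called the {\em root}. The automorphisms of $S_n$ that fix the root and preserve the set of slots act transitively on the slots. Let
$$\phi_n(w)=\rho(S_n,w)+\beta_0\sum_{v\text{ a slot}}w_v^3 .$$

\begin{lemma}\label{lemskel}
For $n\ge1$, the polynomial $\phi_n$ has a sharp maximum of value $\beta_n$.
\end{lemma}
\begin{proof}
Let $x,y$ be the total weights of the two copies of $S_{n-1}$ and $w',w''$ the normalized weightings on them. Let $z$ be the weight of the root. Then
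$$\phi_n(w)=6xyz+\beta_{n-1}(x^3+y^3)-x^3\big(\beta_{n-1}-\phi_{n-1}(w')\big)-y^3\big(\beta_{n-1}-\phi_{n-1}(w'')\big).$$
Apply Lemma \ref{lemedge} and induction, starting from $\phi_0=\beta_0$.
\end{proof}

The five triples $abx,axy,bxz,ayz,byz$ form a tight cycle in the cyclic order $a,x,b,z,y$. For parameters $\beta$ and $\gamma$ let
$$f_\gamma(a,b,x,y,z)=6(abx+axy+bxz+ayz+byz)+\beta(x^3+y^3)+\gamma z^3 .$$

\begin{lemma}\label{lemC5}
Let $0.24\le\beta\le0.2413$. Then $f_\beta$ has a sharp maximum. Its maximizer has $a=b$, and its value lies in $(0.246,0.247)$. If $\gamma<\beta$ is close enough to $\beta$, then every maximizer of $f_\gamma$ has $a>b$.
\end{lemma}
\begin{proof}
First consider a proper face of the simplex, and a maximizer of $f_\beta$ on this face with smallest support. If two vertices of the support lie in no common edge inside the support, then $f_\beta$ is convex under moving weight between them, and the support can be reduced. Any four vertices of the cycle contain such a pair. So the support is a vertex or an edge. As $xyz$ is not an edge, Lemma \ref{lemedge} gives $f_\beta\le0.2413$ on the boundary. At the uniform vector $f_\beta=0.24+3\beta/125>0.245$. Hence all maximizers are interior.

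Put $s=a+b$ and $t=y+z$. Expanding gives
\begin{equation}\label{eqC5}
f_\beta=F(s,t,x)-\tfrac32x(a-b-y+z)^2-\tfrac32\Big(s-x-\frac{\beta t}2\Big)(y-z)^2,
\end{equation}
where $F=\frac32(xs^2+2xst+st^2)+\beta x^3+\frac\beta4t^3$. At a maximizer we have $s-x-\beta t/2>0$. Otherwise $f_\beta$ would be convex in the direction $(1,-1,0,1,-1)$ and would attain its maximum on the boundary. So $a=b$ and $y=z$, and $(s,t,x)$ is a local maximizer of $F$ on the plane $s+t+x=1$.

With $k=\frac12-\frac\beta4$, the partial derivatives of $F$ satisfy $F_s-F_t=3t(x+kt-s)$. On the line $s=x+kt$ they also satisfy
$$F_x-F_t=\tfrac32\Big(\big(k^2-\tfrac\beta2\big)t^2-(1-2\beta)x^2\Big).$$
On the part of this line with $t,x>0$, the last expression has exactly one zero, and this zero is simple. So the maximizer is unique. The differentials of $F_s-F_t$ and $F_x-F_t$ on the plane are independent there, so the Hessian of $F$ on the plane is nonsingular, and hence negative definite. By (\ref{eqC5}) the maximum of $f_\beta$ is sharp.

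By Euler's identity its value is
$$\tfrac13F_s=\frac{\theta^2+(k+1)\theta+\frac12}{(1+k+2\theta)^2},\qquad\text{where }\ \theta=\frac xt=\sqrt{\frac{k^2-\beta/2}{1-2\beta}} .$$
The maximum increases with $\beta$. The formula gives $0.2461\ldots$ at $\beta=0.24$ and $0.2462\ldots$ at $\beta=0.2413$.

Finally let $\gamma<\beta$ be close to $\beta$. Every maximizer of $f_\gamma$ is then interior, so all five partial derivatives are equal there. Those for $a$ and $b$ give $a-b=y-z$. If $y<z$, then exchanging $a$ with $b$ and $y$ with $z$ increases $f_\gamma$. If $y=z$, then the derivatives for $y$ and $z$ differ by $3(\beta-\gamma)y^2\ne0$. Hence $y>z$ and $a>b$.
\end{proof}

The next lemma is a weighted form of the classical count of cyclic triangles in a tournament \cite{KB}.

\begin{lemma}\label{lemtour}
Let $n$ be odd, and let $R_n$ be the $3$-graph of cyclic triangles of a regular tournament on $n$ vertices. If $\gamma\le1/4$, then
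$$\max_w\Big\{\rho(R_n,w)+\gamma\sum_vw_v^3\Big\}=\frac14-\frac{1/4-\gamma}{n^2}.$$
\end{lemma}
\begin{proof}
Let $M$ be the skew-symmetric matrix of the tournament, with entries $\pm1$ off the diagonal. The expression $\frac14(1+M_{xy}M_{yz}+M_{yz}M_{zx}+M_{zx}M_{xy})$ equals $1$ if $xyz\in R_n$, equals $\frac14$ if $x=y=z$, and vanishes otherwise. Therefore
$$\rho(R_n,w)+\frac14\sum_vw_v^3=\frac14-\frac34\sum_vw_v(Mw)_v^2\le\frac14 .$$
Also $\sum_v w_v^3\ge n^{-2}$. The uniform weighting gives equality in both inequalities.
\end{proof}

\section{A non-jump below $1/4$}

By Fact \ref{factjump}, the following result implies Theorem \ref{main1}.

\begin{theo}\label{theorate}
There are $\alpha\in(0.246,0.247)$ and $s_0>0$ such that $\Pi$ meets the interval $[\alpha+0.99s,\alpha+s]$ whenever $0\le s\le s_0$.
\end{theo}

Throughout this section $m=128$, $S=S_7$, $\phi=\phi_7$ and $\beta=\beta_7$. So $S$ has $m$ slots, and Lemma \ref{lemC5} applies to $\beta$.

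\subsection{An infinite chain}

Let $T$ be the $3$-graph with vertices $u_j,v_j$ for $j\ge0$, where $u_j$ and $v_j$ form {\em level} $j$. Its edges are the triples that consist of $u_j$, $v_j$ and one vertex of a level greater than $j$. Put
$$c=\frac{\sqrt3-1}2=0.3660\ldots,\qquad\mu=\frac{1-c}2=0.3169\ldots .$$
For a weighting $\nu$ of $T$, let $t_j$ be the total weight of the levels $j,j+1,\dots$. When $t_j>0$, put $x_j=\nu(u_j)/t_j$ and $y_j=\nu(v_j)/t_j$. For $x,y\ge0$ with $z=1-x-y\ge0$ we have the identity
\begin{equation}\label{eqg}
g(x,y):=\beta_0-6xyz-\beta_0z^3=\sqrt3\,(1-z)(z-c)^2+\tfrac32z(x-y)^2 .
\end{equation}
Thus $g\ge0$, and its only zeros are $(0,0)$ and $(\mu,\mu)$. Since $\rho(T,\nu)=\sum_j6\nu(u_j)\nu(v_j)t_{j+1}$, telescoping gives a formula for the {\em deficit} of $\nu$:
\begin{equation}\label{eqD}
D(\nu):=\beta_0-\rho(T,\nu)=\sum_{j:\,t_j>0}t_j^3\,g(x_j,y_j).
\end{equation}
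Hence $\rho(T)=\beta_0$. This value is attained by the weighting $\nu^*$ with $\nu^*(u_j)=\nu^*(v_j)=\mu c^j$. It is also attained by placing the same weights on any infinite subsequence of the levels, but by no weighting of finite support.

Take disjoint copies $T_1,\dots,T_m,T_1',\dots,T_m'$ of $T$, and let $L$ be a bipartite graph between $\bigcup_i V(T_i)$ and $\bigcup_k V(T_k')$. For a tuple $\bnu=(\nu_1,\dots,\nu_m,\nu_1',\dots,\nu_m')$ of weightings of these copies, define
$$L_{ik}(\bnu)=\sum_{\substack{xy\in L\\ x\in V(T_i),\ y\in V(T'_k)}}\nu_i(x)\nu_k'(y),\qquad L(\bnu)=\sum_{i,k}L_{ik}(\bnu).$$
Let $D(\bnu)$ be the sum of the $2m$ deficits, and let $\bnu^*=(\nu^*,\dots,\nu^*)$.

The key lemma says that $L$ can be given any prescribed weight in such a way that nearly optimum weightings cannot avoid it. We prove it in Subsection 3.4.

\begin{lemma}\label{lemkey}
There is an absolute constant $M$ with the following property. For every $\ell\in(0,1]$ there is a bipartite graph $L$ such that $L(\bnu^*)=\ell$ and
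$$L(\bnu)\ge\ell-M\ell^{1/4}\sqrt{D(\bnu)}$$
for every tuple $\bnu$ of weightings of finite support.
\end{lemma}

\subsection{A vertex with a small advantage}

Let $X$ and $Y$ be the vertex sets of two disjoint copies of $S$, and let $x_0$ be the root in $X$. Take four further vertices $p,q_1,q_2,z$. For $x\in X$ put
$$(A_x,B_x)=\begin{cases}(\{p,q_1\},\{q_2\})&\text{if }x\ne x_0,\\ (\{p,q_2\},\{q_1\})&\text{if }x=x_0.\end{cases}$$
The $3$-graph $H$ on $X\cup Y\cup\{p,q_1,q_2,z\}$ consists of the two copies of $S$ and all triples
$$abx,\quad axy,\quad bxz,\quad ayz,\quad byz\qquad(x\in X,\ y\in Y,\ a\in A_x,\ b\in B_x).$$
In particular, $pxy\in H$ for all $x\in X$ and $y\in Y$. Define
$$Q_\gamma(w)=\rho(H,w)+\beta_0\sum_{v\text{ a slot of $X$ or $Y$}}w_v^3+\gamma w_z^3 .$$

Let $w^X$ and $w^Y$ be the normalized restrictions of $w$ to $X$ and $Y$. If one of these sets has weight zero, we choose the corresponding weighting arbitrarily. Put $\zeta=w^X_{x_0}$. Grouping the edges according to their vertex in $X$ gives
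\begin{align}
Q_\gamma(w)={}&(1-\zeta)\,f_\gamma\big(w_p+w_{q_1},w_{q_2},w(X),w(Y),w_z\big)\notag\\
&+\zeta\,f_\gamma\big(w_p+w_{q_2},w_{q_1},w(X),w(Y),w_z\big)\label{eqQ}\\
&-w(X)^3\big(\beta-\phi(w^X)\big)-w(Y)^3\big(\beta-\phi(w^Y)\big).\notag
\end{align}
By Lemma \ref{lemskel}, $Q_\gamma\le\max f_\gamma$ on the simplex.

\begin{lemma}\label{lemsym}
The polynomial $Q_\beta$ has a unique maximizer $w^0$ on the simplex, and $Q_\beta(w^0)=\max f_\beta$. We have $w^0_p=0$, and all other coordinates of $w^0$ are positive. All first partial derivatives of $Q_\beta$ at $w^0$ are equal, and the Hessian at $w^0$ is negative definite on vectors with coordinate sum zero.
\end{lemma}
\begin{proof}
Let $(a^0,a^0,x^0,y^0,z^0)$ be the maximizer of $f_\beta$. Suppose that $Q_\beta(w)=\max f_\beta$. By (\ref{eqQ}), at least one of the two values of $f_\beta$ is the maximum, so $(w(X),w(Y),w_z)=(x^0,y^0,z^0)$. Then $w^X$ and $w^Y$ both maximize $\phi$, and so $0<\zeta<1$. Hence both values of $f_\beta$ are the maximum, which means that $w_{q_1}=w_{q_2}=a^0$ and $w_p=0$. Conversely, these conditions define a point $w^0$ with $Q_\beta(w^0)=\max f_\beta$.

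Identity (\ref{eqQ}) also holds near $w^0$ when $w_p<0$. The maxima of $f_\beta$ and $\phi$ are sharp. So there is $\eta>0$ such that $Q_\beta(w)\le Q_\beta(w^0)-\eta\|w-w^0\|^2$ on a neighbourhood of $w^0$ in the whole hyperplane $\sum_v w_v=1$. This gives the last two assertions.
\end{proof}

For vectors $\xi$ with coordinate sum zero, let
$$\psi(\xi)=-\tfrac12\,\xi^{\mathsf T}\nabla^2Q_\beta(w^0)\,\xi,\qquad\psi_0=\min\{\psi(\xi):\xi_p=1\}>0 .$$
Fix $\kappa=0.001$. Fix also a closed ball $N$ about $w^0$ in the hyperplane $\sum_v w_v=1$, so small that the following hold.
\begin{itemize}
\item All coordinates except $w_p$ are positive on $N$.
\item On $N$, the quadratic form $-\frac12\nabla^2Q_\beta$ lies between $(1-\kappa/2)\psi$ and $(1+\kappa/2)\psi$.
\end{itemize}

\begin{lemma}\label{lemadv}
Let $\gamma<\beta$ be close enough to $\beta$. Let $\alpha$ be the maximum of $Q_\gamma$ on the face $w_p=0$ of the simplex. Then $0.246<\alpha<0.247$, and $\alpha$ is attained on this face at a unique point $w^1$, which is interior to $N$. Moreover:\\
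$(i)$ $w^1$ gives the same weight $\sigma$ to all slots of $X$, and the same weight $\sigma'$ to all slots of $Y$;\\
$(ii)$ $Q_\gamma(w)<\alpha$ for every weighting $w\notin N$;\\
$(iii)$ there is $E>0$, which tends to $0$ as $\gamma\to\beta$, such that for $w\in N$ and $\xi=w-w^1$,
$$\big|Q_\gamma(w)-\alpha-Ew_p+\psi(\xi)\big|\le\kappa\psi(\xi).$$
\end{lemma}
\begin{proof}
As $\gamma\to\beta$, the polynomial $Q_\gamma$ converges to $Q_\beta$ together with its derivatives. By Lemma \ref{lemsym}, $\alpha\to\max f_\beta$, all maximizers on the face tend to $w^0$, and $(ii)$ holds. On $N$ the form $-\frac12\nabla^2Q_\gamma$ lies between $(1-\kappa)\psi$ and $(1+\kappa)\psi$. So $Q_\gamma$ is strictly concave on $N$ and $w^1$ is unique. Now $(i)$ follows from the symmetries of $S$.

At $w^1$, all partial derivatives of $Q_\gamma$ other than the one for $p$ have a common value. Let $E$ be the derivative for $p$ minus this value. Taylor's theorem gives the inequality in $(iii)$, and $E\to0$ by Lemma \ref{lemsym}.

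It remains to show that $E>0$. By Lemma \ref{lemC5}, every maximizer $(a,b,\dots)$ of $f_\gamma$ has $a>b$. Taking $w_{q_1}=w_{q_2}=b$ and $w_p=a-b$ in (\ref{eqQ}) shows that the maximum of $Q_\gamma$ on the simplex is $\max f_\gamma$. At $w^1$ we have $0<\zeta<1$, and the two arguments of $f_\gamma$ in (\ref{eqQ}) differ by exchanging the first two coordinates. They cannot both be maximizers, so $\alpha<\max f_\gamma$. If $E\le0$, then $(ii)$ and the inequality in $(iii)$ would give $Q_\gamma\le\alpha$ on the whole simplex, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{theorate}}

Substitute $T$ for every slot of $S$. By (\ref{eqsub}), (\ref{eqD}) and Lemma \ref{lemskel}, the resulting $3$-graph has $\rho=\beta$, and no weighting of finite support attains this value. So it has finite subgraphs $J$ with $\gamma:=\rho(J)<\beta$ and $\gamma$ arbitrarily close to $\beta$. We choose such a $J$, with $\gamma$ close enough to $\beta$ for Lemma \ref{lemadv} and for the estimates below. The implied constants in this subsection depend only on $H$, $N$ and $M$.

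Let $0<\varepsilon<E$ and put
$$\ell=\frac{E-\varepsilon}{6\sigma\sigma'} .$$
Then $\ell=O(E)$, so $\ell$ is as small as we wish, uniformly in $\varepsilon$. Let $L$ be the graph given by Lemma \ref{lemkey}.

In $H$, substitute $T_1,\dots,T_m$ for the slots of $X$, substitute $T_1',\dots,T_m'$ for the slots of $Y$, and substitute $J$ for $z$. Then delete all edges $pxy$ with $xy\in L$. Call the resulting infinite $3$-graph $G$. We claim that, for all small $\varepsilon$,
\begin{equation}\label{eqmain}
\frac{\varepsilon^2}{4(1+2\kappa)\psi_0}\le\rho(G)-\alpha\le\frac{\varepsilon^2}{4(1-2\kappa)\psi_0}.
\end{equation}

A weighting of $G$ is described by a weighting $w$ of $H$, a tuple $\bnu$, and a weighting of $J$. We may take the last of these to be optimum. Let $w_i$ and $w_k'$ be the total weights of $T_i$ and $T_k'$. By (\ref{eqsub}), the value of the weighting is
\begin{equation}\label{eqvalue}
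P=Q_\gamma(w)-\sum_iw_i^3D(\nu_i)-\sum_k(w_k')^3D(\nu_k')-6w_p\sum_{i,k}w_iw_k'L_{ik}(\bnu).
\end{equation}

{\em The upper bound.} We may assume that the weighting has finite support. If $w\notin N$, then $P\le Q_\gamma(w)<\alpha$. So let $w\in N$ and $\xi=w-w^1$, and note that $\xi_p=w_p\ge 0$. Every product $w_iw_k'$ lies in $(0,1]$ and equals $\sigma\sigma'+O(\|\xi\|)$. Bounding these products below by the smallest of them and applying Lemma \ref{lemkey}, we get
$$\sum_{i,k}w_iw_k'L_{ik}(\bnu)\ge\sigma\sigma'\ell-O(\ell\|\xi\|)-M\ell^{1/4}\sqrt{D(\bnu)} .$$
Let $\eta>0$ be a lower bound for the cubes of the slot weights on $N$. Since $E-6\sigma\sigma'\ell=\varepsilon$, Lemma \ref{lemadv}$(iii)$ and (\ref{eqvalue}) give
$$P\le\alpha+\varepsilon w_p-(1-\kappa)\psi(\xi)+O(\ell\|\xi\|^2)+6M\ell^{1/4}w_p\sqrt{D(\bnu)}-\eta D(\bnu).$$
The last two terms add up to at most $9M^2\sqrt\ell\,w_p^2/\eta$. As $\psi$ is positive definite and $\ell$ is small, we obtain
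$$P\le\alpha+\varepsilon w_p-(1-2\kappa)\psi(\xi)\le\alpha+\varepsilon w_p-(1-2\kappa)\psi_0w_p^2 .$$
Maximizing over $w_p$ gives the upper bound in (\ref{eqmain}).

{\em The lower bound.} Let $\xi^*$ satisfy $\xi^*_p=1$ and $\psi(\xi^*)=\psi_0$. Take $\bnu=\bnu^*$ and $w=w^1+\theta\xi^*$. For small $\theta>0$ this is a weighting in $N$. All deficits vanish, and $\sum_{i,k}w_iw_k'L_{ik}(\bnu^*)=\sigma\sigma'\ell+O(\ell\theta)$. Hence
$$P\ge\alpha+\varepsilon\theta-(1+\kappa)\psi_0\theta^2-O(\ell\theta^2)\ge\alpha+\varepsilon\theta-(1+2\kappa)\psi_0\theta^2 .$$
The choice $\theta=\varepsilon/(2(1+2\kappa)\psi_0)$ proves the lower bound in (\ref{eqmain}).

Given a small $s>0$, choose $\varepsilon$ so that the right side of (\ref{eqmain}) equals $s$. The left side then exceeds $0.99s$, and $\rho(G)\in\Pi$. The number $\alpha$ does not depend on $\varepsilon$. The case $s=0$ follows because $\Pi$ is closed. \hfill\rule{6pt}{6pt}

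\subsection{Proof of Lemma \ref{lemkey}}

In this subsection all implied constants are absolute. We first show that a weighting of small deficit leaves enough weight on the deep levels.

\begin{lemma}\label{lemtail}
For every weighting $\nu$ of $T$ and every $j\ge0$, we have $t_j\ge c^j-2\sqrt{D(\nu)/c^j}$.
\end{lemma}
\begin{proof}
Write $D=D(\nu)$. The case $j=0$ is clear. Assume the bound for $j$. We may suppose that $2\sqrt{D/c^{j+1}}<c^{j+1}$, since otherwise the bound for $j+1$ is trivial. Then $t_j\ge c^j-c^{j+3/2}>c^j/2$. If $t_{j+1}<ct_j$, then (\ref{eqg}) and (\ref{eqD}) give
$$D\ge\sqrt3\,(t_j-t_{j+1})(ct_j-t_{j+1})^2\ge\sqrt3\,(1-c)\,t_j(ct_j-t_{j+1})^2\ge\tfrac12c^j(ct_j-t_{j+1})^2 .$$
So in all cases
$$t_{j+1}\ge ct_j-\sqrt{2D/c^j}\ge c^{j+1}-(2c+\sqrt2)\sqrt{D/c^j}.$$
Since $(2c+\sqrt2)\sqrt c<2$, the bound for $j+1$ follows.
\end{proof}

Partition $V(T)$ into the {\em blocks} $I_0=\{u_0\}$ and $I_j=\{v_{j-1},u_j\}$ for $j\ge1$. Each $I_j$ with $j\ge1$ joins two consecutive levels. A {\em digit sequence} is a sequence $\omega=(\omega_0,\omega_1,\dots)$ with $\omega_0=9$ and $\omega_j\in\{0,1,\dots,7\}$ for $j\ge1$. Define
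$$K_\omega(\nu)=2\sum_{j\ge0}\nu(I_j)^2+\sum_{j\ge0}\omega_j\,\nu(u_j)^2 .$$
The next lemma shows that nothing is gained by skipping levels to reach larger digits.

\begin{lemma}\label{lemskip}
For every digit sequence $\omega$ and every weighting $\nu$ of finite support,
$$K_\omega(\nu)\le K_\omega(\nu^*)+O\big(\sqrt{D(\nu)}\big).$$
\end{lemma}
\begin{proof}
With the convention $\nu(v_{-1})=0$, we have $K_\omega(\nu)=\sum_j\Gamma_j$, where
$$\Gamma_j=(\omega_j+2)\nu(u_j)^2+2\nu(v_j)^2+4\nu(v_{j-1})\nu(u_j).$$
Put
$$V_j=\mu^2\sum_{i\ge0}(\omega_{j+i}+4+4c)c^{2i},\qquad\overline V=\frac{(11+4c)\mu^2}{1-c^2}.$$
Then $K_\omega(\nu^*)=V_0$ and $V_j=(\omega_j+4+4c)\mu^2+c^2V_{j+1}$. Since $7/(1-c^2)<9$, we have
\begin{equation}\label{eqV}
V_0\ge\overline V\qquad\text{and}\qquad\overline V-9\mu^2\le V_j\le\overline V\quad\text{for }j\ge1 .
\end{equation}
Define
$$\Phi_j=\max\big\{V_jt_j^2+4\mu\,\nu(v_{j-1})t_j,\ \ \overline Vt_j^2\big\},\qquad W_j=\Gamma_j+\Phi_{j+1}-\Phi_j .$$
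We have $\Phi_0=V_0$, and $\Phi_j=0$ for large $j$. So $K_\omega(\nu)-V_0=\sum_jW_j$, where only the indices with $t_j>0$ contribute.

Fix such an index $j$. Keep $t_j$ and $\nu(v_{j-1})$ fixed, and regard $W_j$ as a function of $(x_j,y_j)$. We claim that $W_j\le0$ at both zeros of $g$.

{\em Case 1.} $(x_j,y_j)=(0,0)$. Then $\Gamma_j=0$, and $\Phi_{j+1}=\overline Vt_j^2\le\Phi_j$ by (\ref{eqV}).

{\em Case 2.} $(x_j,y_j)=(\mu,\mu)$. Then $t_{j+1}=ct_j$. By (\ref{eqV}) and $9c<4$, we have $(\overline V-V_{j+1})c^2\le4\mu^2c$. So $\Phi_{j+1}=(c^2V_{j+1}+4\mu^2c)t_j^2$, and
$$\Gamma_j+\Phi_{j+1}=V_jt_j^2+4\mu\,\nu(v_{j-1})t_j\le\Phi_j .$$

This proves the claim. Now $\Phi_j$ does not depend on $(x_j,y_j)$. The term $\Gamma_j$ and both expressions in the maximum defining $\Phi_{j+1}$ are quadratic polynomials in $(x_j,y_j)$, with coefficients $O(t_j^2+t_j\nu(v_{j-1}))$. Let $\delta_j$ be the distance from $(x_j,y_j)$ to the nearer zero of $g$. Then $\delta_j\le1$ and
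$$W_j\le O\big(t_j^2+t_j\nu(v_{j-1})\big)\,\delta_j .$$
If $\nu(v_{j-1})>4t_j$, then $x_{j-1}+y_{j-1}>4/5$. This gives $\delta_{j-1}>1/10$, and hence $t_j\nu(v_{j-1})\delta_j\le10\,t_{j-1}^2\delta_{j-1}$. Consequently
$$K_\omega(\nu)-V_0\le O\Big(\sum_jt_j^2\delta_j\Big).$$

Next, $\delta_j^2=O\big((x_j+y_j)\,g(x_j,y_j)\big)$. Indeed, by (\ref{eqg}), $g$ is at least a constant multiple of $x+y$ near $(0,0)$, and at least a constant multiple of the squared distance from $(\mu,\mu)$ near that point. Elsewhere $g$ and $x+y$ are bounded away from zero. As $t_j(x_j+y_j)=t_j-t_{j+1}$, the Cauchy--Schwarz inequality and (\ref{eqD}) give
$$\sum_jt_j^2\delta_j=O\Big(\sum_j\sqrt{t_j-t_{j+1}}\,\sqrt{t_j^3\,g(x_j,y_j)}\Big)=O\big(\sqrt{D(\nu)}\big).$$
This completes the proof.
\end{proof}

We now construct $L$. It depends on an integer $d\ge0$, a digit sequence $\omega$, and an integer $n$ with $0\le n\le117m$. Put $\tau=c^d$. Let $U_i\subseteq V(T_i)$ and $U_k'\subseteq V(T_k')$ consist of the levels $d,d+1,\dots$. We identify each of these sets with $V(T)$ by shifting the levels down by $d$. The indices $i$ and $k$ are read modulo $m$. Call a pair $(i,k)$ {\em active} in each of the following three cases, and assign to it a set of {\em exceptions} in $U_i\times U_k'$.
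\begin{itemize}
\item $k-i\in\{0,1\}$. The exceptions are the pairs in $\bigcup_jI_j\times I_j$.
\item $k-i=e\in\{2,\dots,10\}$. The exceptions are the pairs $(u_j,u_j)$ with $\omega_j\ge e-1$.
\item $(i,k)$ is one of $n$ arbitrarily chosen pairs among the remaining $117m$. There are no exceptions.
\end{itemize}
For each active $(i,k)$, let $L$ contain all pairs of $U_i\times U_k'$ that are not exceptions. It has no other edges.

Suppose that all the sets $U_i$ and $U_k'$ have positive weight under $\bnu$. Let $\hat\nu_i$ and $\hat\nu_k'$ be the normalized restrictions to these sets, viewed as weightings of $T$. For active $(i,k)$, let $\Sigma_{ik}\in[0,1]$ be the weight of the exceptions under $\hat\nu_i\times\hat\nu_k'$. Then
\begin{equation}\label{eqLik}
L_{ik}(\bnu)=\nu_i(U_i)\,\nu_k'(U_k')\,(1-\Sigma_{ik}).
\end{equation}
For each $i$, the set $I_j\times I_j$ is excepted for two values of $k$, and the pair $(u_j,u_j)$ is excepted for $\omega_j$ further values. The same holds for each $k$. So the inequality $xy\le(x^2+y^2)/2$ gives
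\begin{equation}\label{eqexc}
\sum_{(i,k)\text{ active}}\Sigma_{ik}\le\frac12\sum_iK_\omega(\hat\nu_i)+\frac12\sum_kK_\omega(\hat\nu_k'),
\end{equation}
with equality when $\bnu=\bnu^*$. In that case all the restrictions equal $\nu^*$ and all the sets $U_i,U_k'$ have weight $\tau$. Therefore
\begin{equation}\label{eqLstar}
L(\bnu^*)=\tau^2\big(11m+n-mK_\omega(\nu^*)\big).
\end{equation}

{\em Choice of the parameters.} We have
$$K_\omega(\nu^*)=\mu^2\Big(\frac{4+4c}{1-c^2}+9+\sum_{j\ge1}\omega_jc^{2j}\Big)\in(0,2).$$
Since $c^2>1/8$, greedy expansion shows that the last sum takes every value in $[0,1]$. As $m\mu^2>1$, the number $mK_\omega(\nu^*)$ takes every value in some interval of length $1$ inside $(0,2m)$. Letting $n$ vary as well, we see from (\ref{eqLstar}) that $L(\bnu^*)/\tau^2$ takes every value in $[11m,126m]$. Because $126/11>c^{-2}$, the intervals $[11mc^{2d},126mc^{2d}]$ with $d\ge0$ cover $(0,1]$. So we can choose the parameters with
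$$L(\bnu^*)=\ell\qquad\text{and}\qquad\tau^2\le\ell\le126m\tau^2 .$$

{\em The lower bound.} Let $\bnu$ be a tuple of weightings of finite support, and write $D=D(\bnu)$. As $\sqrt\tau\le\ell^{1/4}$, it is enough to prove that $L(\bnu)\ge\ell-O(\sqrt{\tau D})$. If $D\ge\tau^3/16$, this follows from $L(\bnu)\ge0$ and $\ell=O(\tau^2)$.

Assume that $D<\tau^3/16$. By Lemma \ref{lemtail}, each of the sets $U_i$ and $U_k'$ has weight at least $\tau-2\sqrt{D/\tau}\ge\tau/2$. So (\ref{eqLik}) gives, for active $(i,k)$,
$$L_{ik}(\bnu)\ge\tau^2(1-\Sigma_{ik})-4\sqrt{\tau D}.$$
By (\ref{eqD}) we have $D(\nu_i)\ge\nu_i(U_i)^3D(\hat\nu_i)$. Hence $D(\hat\nu_i)\le8D/\tau^3$, and likewise $D(\hat\nu_k')\le8D/\tau^3$. Lemma \ref{lemskip} and (\ref{eqexc}) now show that
$$\sum_{(i,k)\text{ active}}\Sigma_{ik}\le mK_\omega(\nu^*)+O\big(\sqrt{D/\tau^3}\big).$$
Summing over the $11m+n$ active pairs and comparing with (\ref{eqLstar}), we obtain $L(\bnu)\ge\ell-O(\sqrt{\tau D})$, as required. \hfill\rule{6pt}{6pt}

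\section{An interval of Tur\'an densities}

We first turn Theorem \ref{theorate} into a short interval, and then move this interval towards $1/4$. For $\gamma,\eta\in[0.245,0.25]$, let $\Lambda(\gamma,\eta)$ be the maximum of
$$6xyz+\gamma x^3+\eta(y^3+z^3)$$
on the simplex. By Fact \ref{factsub}, $\Lambda(\gamma,\eta)\in\Pi$ whenever $\gamma,\eta\in\Pi$. Let $\Lambda_0(\gamma,\eta)$ be the maximum of the same polynomial over the points of the simplex with $x,y,z\in[0.3,0.35]$. At these points
$$0.027\le x^3\le0.043\qquad\text{and}\qquad0.054\le y^3+z^3\le0.086 .$$
So the difference quotients of $\Lambda_0$ lie in $[0.027,0.043]$ for the first variable, and in $[0.054,0.086]$ for the second.

\begin{lemma}\label{lembox}
$\Lambda(\gamma,\eta)=\max\{\Lambda_0(\gamma,\eta),\gamma,\eta\}$.
\end{lemma}
\begin{proof}
On the boundary of the simplex the maximum is $\max\{\gamma,\eta\}$. Consider an interior maximizer. All three partial derivatives equal $3\Lambda$ there, so
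$$0.245\le\Lambda\le2yz+\frac{x^2}4\le\frac{(1-x)^2}2+\frac{x^2}4,$$
and the same holds after permuting the variables. The right side is less than $0.245$ for $x\in[0.35,0.9]$. If $x>0.9$, then $\Lambda\le2xz+y^2/4<0.21$, which is impossible. So all three coordinates are less than $0.35$, and hence greater than $0.3$.
\end{proof}

\begin{lemma}\label{leminterval}
The set $\Pi$ contains an interval of positive length inside $(0.247,0.25)$.
\end{lemma}
\begin{proof}
Let $\alpha$ and $s_0$ be as in Theorem \ref{theorate}. Reducing $s_0$, we may assume that $\alpha+s_0<0.247$. The uniform vector shows that $\Lambda_0(0.247,\alpha)>0.247$. Lemma \ref{lemtour} with $n=3$ gives $\Lambda_0(\frac14,\alpha)<\Lambda_0(\frac14,\frac14)\le\frac14$. So there is $\gamma^*\in(0.247,0.25)$ with $\Lambda_0(\gamma^*,\alpha)=\gamma^*$.

Choose $t_0>0$ with $\gamma^*+t_0<1/4$ and $t_0\le0.054s_0$, and put $I=[\gamma^*,\gamma^*+t_0]$. For $\gamma\in I$ define
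$$\operatorname{gap}(\gamma)=\gamma-\max\big(\Pi\cap[0,\gamma]\big).$$
We show that this function vanishes on $I$.

Let $\gamma=\gamma^*+t\in I$. There is $s\in[0,t/0.054]$ with $\Lambda_0(\gamma^*,\alpha+s)=\gamma$. By Theorem \ref{theorate} we can choose $\eta\in\Pi\cap[\alpha+0.99s,\alpha+s]$. Then $\Lambda_0(\gamma^*,\eta)\le\gamma$, while
$$\Lambda_0(\gamma,\eta)\ge\gamma+0.027t-0.086\cdot0.01s\ge\gamma .$$
Hence $\Lambda_0(\gamma',\eta)=\gamma$ for some $\gamma'\in[\gamma^*,\gamma]$. By Lemma \ref{lembox}, also $\Lambda(\gamma',\eta)=\gamma$.

Put $\gamma''=\gamma'-\operatorname{gap}(\gamma')$. Then $\gamma''\in\Pi$, and $\gamma''\ge\alpha$ because $\alpha\in\Pi$. So $\Lambda(\gamma'',\eta)\in\Pi$, and
$$\gamma\ge\Lambda(\gamma'',\eta)\ge\Lambda_0(\gamma'',\eta)\ge\gamma-0.043\operatorname{gap}(\gamma').$$
Thus $\operatorname{gap}(\gamma)\le0.043\operatorname{gap}(\gamma')$. Taking the supremum over $\gamma\in I$ shows that $\operatorname{gap}$ vanishes on $I$, that is, $I\subseteq\Pi$.
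\end{proof}

\noindent{\it Proof of Theorem \ref{main2}.}
By Lemma \ref{leminterval}, there are $0<r_1<r_2$ with $[\frac14-r_2,\frac14-r_1]\subseteq\Pi$. By Fact \ref{factsub} and Lemma \ref{lemtour},
$$\Big[\frac14-\frac{r_2}{n^2},\ \frac14-\frac{r_1}{n^2}\Big]\subseteq\Pi\qquad\text{for every odd }n .$$
The intervals for $n$ and $n+2$ overlap as soon as $(1+2/n)^2\le r_2/r_1$. Since $\Pi$ is closed, it contains $[\frac14-2\delta,\frac14]$ for some $\delta>0$. Both assertions now follow from Fact \ref{factjump}. \hfill\rule{6pt}{6pt}

\section{Remark}

By Theorem \ref{main1} and the result of Erd\H{o}s, the infimum of the non-jumps for $3$-graphs lies in $[2/9,0.247)$. We have not decided Erd\H{o}s's question whether $2/9$ itself is a jump. Our construction contains the tight $5$-cycle, for which $\rho\ge0.24$, so it cannot reach $2/9$. We also do not know whether $1/4$ is a jump, and we have made no attempt to estimate $\delta$.

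The same intervals appear in the problem of $K_4^{3-}$. This $3$-graph covers pairs, so its Tur\'an density equals its Lagrangian density (see \cite{WP}), and the common value is at least $2/7$ by \cite{FF}. A $3$-graph with $\rho\le1/4$ is $K_4^{3-}$-free because $\rho(K_4^{3-})=8/27$, and substitution preserves $K_4^{3-}$-freeness. Let $G$ be $K_4^{3-}$-free. The maximum of $\rho(G,w)+\gamma\sum_v w_v^3$ is continuous and strictly increasing in $\gamma$. As $\gamma$ runs through $(1/4-\delta,1/4)$, it therefore sweeps out an interval of $\Pi$ between $\rho(G)$ and $\pi(K_4^{3-})$. So, whatever the value of $\pi(K_4^{3-})$ is, there are intervals of Tur\'an densities below it and arbitrarily close to it.

\begin{thebibliography}{99}

\bibitem{BT} R. Baber and J. Talbot, Hypergraphs do jump, {\em Combin. Probab. Comput.} 20 (2011), 161--171.

\bibitem{Erdos} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, {\em Israel J. Math.} 2 (1964), 183--190.

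\bibitem{FF} P. Frankl and Z. F\"uredi, An exact result for $3$-graphs, {\em Discrete Math.} 50 (1984), 323--328.

\bibitem{FPRT} P. Frankl, Y. Peng, V. R\"odl and J. Talbot, A note on the jumping constant conjecture of Erd\H{o}s, {\em J. Combin. Theory Ser. B} 97 (2007), 204--216.

\bibitem{FR} P. Frankl and V. R\"odl, Hypergraphs do not jump, {\em Combinatorica} 4 (1984), 149--159.

\bibitem{GS} B. Gillott and B. Randall Shaw, A note on hypergraph non-jumps, arXiv:2612.05804.

\bibitem{Keevash} P. Keevash, Hypergraph Tur\'an problems, in {\em Surveys in Combinatorics 2011}, Cambridge University Press, 2011, 83--139.

\bibitem{KB} M. G. Kendall and B. Babington Smith, On the method of paired comparisons, {\em Biometrika} 31 (1940), 324--345.

\bibitem{LM} X. Liu and D. Mubayi, The number $4/9$ is a non-jump for $3$-graphs, preprint, 2026.

\bibitem{LP} X. Liu and O. Pikhurko, Intervals of hypergraph Tur\'an densities, arXiv:2605.25914.

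\bibitem{MS} T. S. Motzkin and E. G. Straus, Maxima for graphs and a new proof of a theorem of Tur\'an, {\em Canad. J. Math.} 17 (1965), 533--540.

\bibitem{MR} D. Mubayi and V. R\"odl, On the Tur\'an number of triple systems, {\em J. Combin. Theory Ser. A} 100 (2002), 136--152.

\bibitem{Pikhurko} O. Pikhurko, On possible Tur\'an densities, {\em Israel J. Math.} 201 (2014), 415--454.

\bibitem{Shaw} B. Randall Shaw, Minimal hypergraph non-jumps, preprint, 2025.

\bibitem{WP} B. Wu and Y. Peng, Lagrangian densities of short $3$-uniform linear paths and Tur\'an numbers of their extensions, arXiv:1902.07134.

\bibitem{YP} Z. Yan and Y. Peng, Non-jumping Tur\'an densities of hypergraphs, {\em Discrete Math.} 346 (2023).

\end{thebibliography}

\end{document}
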